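# A finitary isomorphism theorem for hidden Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two mixing hidden Markov chains with finitely many states and symbols are finitarily isomorphic if and only if they have the same entropy rate. Such a process can therefore be coded into an i.i.d. sequence, and back, by stationary codes that compute each output symbol from finitely many input symbols. This extends the theorem of Keane and Smorodinsky (1979) from Markov chains to their functions. The result holds also for general state spaces under a two-sided Doeblin condition, and for Gibbs measures with Hölder potentials, but it can fail for countable state spaces. We show in addition that Kaijser's subrectangularity condition is necessary and sufficient for the model to split finitarily into the observations and independent noise. The proofs use the stability of a filter in place of regeneration.

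## 1. Introduction

In 1957, Blackwell [4] expressed the entropy rate of a function $Y$ of a finite Markov chain as an integral against an invariant measure of the filter. The question of when this measure is unique was settled by Chigansky and van Handel [7], following Kaijser [10] and Kochman and Reeds [14]. This paper concerns the question that comes after Blackwell's formula: to what extent does the entropy rate determine the source?

Ornstein's theory gives a first answer [8, 17]. If the hidden chain is irreducible and aperiodic, then $Y$ is isomorphic to every i.i.d. process of the same entropy. The isomorphism is only measurable, so that a single output symbol may depend on the entire infinite input. A code that can be carried out without error must be *finitary*: it must read finitely many input symbols, stop, and return a symbol that never needs to be revised. We show that both the isomorphism and its inverse can be chosen in this way.

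### 1.1. The contributions of Keane, Smorodinsky and Rudolph

Keane and Smorodinsky proved that entropy is a complete finitary invariant for i.i.d. processes [12] and for finite mixing Markov chains [13]. Their codes cut the sequence at the occurrences of a marker, and match the resulting independent blocks by a marriage lemma. Rudolph gave an abstract characterization of the processes that are finitarily isomorphic to i.i.d. ones [19], and used it to treat countable Markov chains with exponential return times [20]. Smorodinsky [21] obtained the same conclusion for finitely dependent processes.

Each of these classes has exact independence built into it. Hidden Markov chains, which are surveyed in [2, 6], generally do not. If a symmetric binary chain is observed through a binary symmetric channel, then, apart from degenerate parameter values, all products of the matrices defining the filter have rank two. No observed word makes the past and the future independent.

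One might hope to deduce the result from a finitary version of Ornstein's theorem that factors of Bernoulli shifts are Bernoulli. Gabor [9] showed that this version is false. Gibbs measures present a similar difficulty. They admit a regenerative representation [15], but its regeneration times involve additional randomness, which an invertible code cannot use. To our knowledge, the finitary isomorphism problem has been open for both classes.

### 1.2. Regeneration and filter stability

The natural substitute for independence is the forgetting of the initial condition by the filter. There are two obstacles to using it.

First, the filter need not forget [7, 10]. We therefore condition on a coarser process $N$, which records only the occurrences of one long word. Suitable patterns in $N$ leave windows of observations entirely unspecified, and the filter forgets across these windows.

Second, forgetting gives only approximate independence, while the output of the code must have exactly the prescribed law. We resolve this by proving a marriage lemma *with a margin*. It produces matchings that are mostly deterministic and yet remain feasible under all small perturbations of the two marginals in Hilbert's projective metric. The size of the permitted perturbation does not depend on the length of the blocks.

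The hierarchy of markers, the alternation between the two directions of the code, and the grouping of words according to their probability are taken from [12]. Projective contraction goes back to Birkhoff [3] and was applied to filters in [1]. The proof of our marriage lemma uses random rounding with a union bound over cuts, in the manner of [11].

### 1.3. Contributions of this paper

Theorem 2.1 shows that a function of a finite irreducible chain is finitarily isomorphic to an i.i.d. process exactly when it is totally ergodic. No positivity is assumed, and the filter need not be uniquely ergodic.

Theorem 2.2 gives the same conclusion under a general Condition (D). This covers the usual mixing condition of filtering theory, Gibbs measures and their block factors. It follows that mixing Anosov diffeomorphisms with Hölder equilibrium states are classified by entropy, up to homeomorphism between sets of full measure.

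Theorem 2.4 returns to Kaijser's condition, which is sufficient but not necessary for unique ergodicity of the filter. We prove that it is necessary and sufficient for the signal to be a finitary function of the observations and independent noise.

### 1.4. Organization of the paper

Section 2 fixes the setting and states the results. Section 3 contains the main construction, which is an isomorphism theorem relative to a common factor. We deduce Theorem 2.2 from it in Section 4, and Theorems 2.1 and 2.4 in Section 5. Section 6 verifies Condition (D) in examples and gives a counterexample with a countable state space. Two routine lemmas are proved in the Appendix.

## 2. Preliminaries and main results

### 2.1. The canonical setup and standing assumptions

Let $E$ be a Polish space and $F$ a finite set. Let $M(y)$, $y\in F$, be nonnegative kernels on $E$ such that $P=\sum_yM(y)$ is a transition kernel with invariant probability measure $\lambda$. We consider the stationary chain $(X_t,Y_t)_{t\in\mathbb Z}$ with $X_0\sim\lambda$ and
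$$\mathbf P\big(X_t\in\cdot\,,\,Y_t=y\mid (X_k,Y_k)_{k<t}\big)=M(y)(X_{t-1},\cdot\,).$$
For a word $w=y_1\cdots y_n$ put $M(w)=M(y_1)\cdots M(y_n)$. These operators act on $L^\infty(\lambda)$. For every event $A$ determined by $(X_t,Y_t)_{t\le0}$,
$$\mathbf P(A,\;Y_1\cdots Y_n=w)=\mathbf E\big[1_A\,(M(w)1)(X_0)\big].\tag{2.1}$$
Every stationary $F$-valued sequence has a representation of this form, with $X_t=(Y_k)_{k\le t}$. We call this the *canonical representation*.

We write $h(\cdot)$ for the entropy rate and $\Theta$ for the shift. With $\pi=\mathbf P(X_0\in\cdot\mid Y_k,\,k\le0)$, Blackwell's formula reads
$$h(Y)=-\mathbf E\sum_{y\in F}\pi M(y)1\,\log \pi M(y)1 .$$

### 2.2. Finitary codes

A *process* is a stationary sequence indexed by $\mathbb Z$ with values in a finite alphabet. A *factor map* $\varphi$ between processes is a measurable map that commutes with the shift and sends one law to the other. It is *finitary* if for almost every $x$ there is an $n$ such that $\varphi(x')_0=\varphi(x)_0$ for almost every $x'$ that agrees with $x$ on $[-n,n]$.

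A *finitary isomorphism* is a finitary factor map with a finitary inverse. It restricts to a homeomorphism between invariant sets of full measure. A map from $(V,Y)$ to $(V,Z)$ is *over $V$* if it leaves the first component unchanged.

A process is *finitarily Bernoulli* if it is finitarily isomorphic to an i.i.d. process. Since i.i.d. processes of equal entropy are finitarily isomorphic [12], so are any two finitarily Bernoulli processes of equal entropy rate. A process is *totally ergodic* if it is ergodic under every $\Theta^k$, $k\ge1$.

We write $a=e^{\pm\psi}b$ to mean $e^{-\psi}b\le a\le e^{\psi}b$. A process $Y$ is *$\psi$-mixing* if there are numbers $\psi_g\to0$ such that, for large $g$,
$$\mathbf P(A\cap A')=e^{\pm\psi_g}\mathbf P(A)\mathbf P(A')$$
whenever $A\in\sigma(Y_t:t\le0)$ and $A'\in\sigma(Y_t:t>g)$. Both sides are measures in each argument, so bounds of this kind need only be checked on cylinder sets.

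### 2.3. Main results

**Theorem 2.1.** *Suppose that $E$ is finite and $P$ is irreducible. The following are equivalent:*

1. *$Y$ is totally ergodic.*
2. *$Y$ is finitarily Bernoulli.*

*These conditions hold whenever $P$ is aperiodic. Two hidden Markov chains that satisfy them are finitarily isomorphic if and only if they have the same entropy rate.*

We derive this from a result for general state spaces. Given a convex cone $\mathcal C$ containing $0$, write $f\preceq f'$ when $f'-f\in\mathcal C$.

**Condition (D).** There exist a convex cone $\mathcal C$ of nonnegative functions in $L^\infty(\lambda)$, an integer $m\ge1$ and a constant $0<c<1$ such that:

1. $1\in\mathcal C$, and $M(y)\mathcal C\subset\mathcal C$ for every $y\in F$.
2. $c\,\lambda(f)1\preceq P^mf\preceq c^{-1}\lambda(f)1$ for every $f\in\mathcal C$.

**Theorem 2.2.** *If Condition (D) holds, then $Y$ is finitarily Bernoulli.*

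**Corollary 2.3.** *The following processes are finitarily Bernoulli:*

1. *The process $Y$ in any model such that $c\lambda\le P^m(x,\cdot)\le c^{-1}\lambda$ for some $m\ge1$, $c>0$ and all $x\in E$.*
2. *The Gibbs measure of a Hölder potential on a topologically mixing shift of finite type, and each of its sliding block factors.*

*Moreover, two topologically mixing Anosov diffeomorphisms, equipped with equilibrium states of Hölder potentials that have equal entropy, are conjugate by a measure-preserving homeomorphism between invariant sets of full measure.*

Our last result concerns the signal and the observations together.

**Condition (K).** There is a word $w$ such that $M(w)$ is nonzero and *subrectangular*, meaning that $\{(i,j):M(w)_{ij}>0\}$ is a product set.

**Theorem 2.4.** *Suppose that $E$ is finite and $P$ is irreducible and aperiodic. The following are equivalent:*

1. *Condition (K) holds.*
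2. *For some i.i.d. process $W$ independent of $Y$, there is a finitary isomorphism from $(Y,W)$ to $(Y,X)$ over $Y$.*
3. *For some i.i.d. process $W$ independent of $Y$, there is a finitary factor map from $(Y,W)$ to $(Y,X)$ over $Y$.*

By an example of Kochman and Reeds [14], these properties are strictly stronger than unique ergodicity of the filter.

## 3. A relative isomorphism theorem

Let $(V,Y)$ be an ergodic process, and let $u$ be a word of length $L$ in the alphabet of $V$. Write $u^g$ for the concatenation of $g$ copies of $u$, and put $\Gamma_g=\{V_1\cdots V_{gL}=u^g\}$.

**Condition (M).**

1. $\mathbf P(\Gamma_g)>0$ for all $g$, and $\mathbf P(\Gamma_g)\to0$.
2. There are numbers $\psi_g\to0$ such that, for all large $g$,
$$\mathbf P(A\cap A'\mid\Gamma_g)=e^{\pm\psi_g}\,\mathbf P(A\mid\Gamma_g)\,\mathbf P(A'\mid\Gamma_g)$$
whenever $A\in\sigma(V_t,Y_t:t\le0)$ and $A'\in\sigma(V_t,Y_t:t>gL)$.

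Note that the values of $Y$ on $[1,gL]$ are not conditioned upon.

**Theorem 3.1.** *Let $(V,Y)$ and $(V,Z)$ be ergodic processes whose first components have the same law. Suppose that both satisfy Condition (M) with the same word $u$, and that $h(V,Y)=h(V,Z)$. Then they are finitarily isomorphic over $V$.*

Throughout this section we use the same numbers $\psi_g$ for both processes, consider only values of $g$ for which part 2 of Condition (M) holds, and set
$$h=h(V,Y)-h(V)=h(V,Z)-h(V).$$

### 3.1. Couplings with a margin

For probability vectors $p,p'$ with the same finite support, Hilbert's distance is
$$\varrho(p,p')=\log\max_{a,a'}\frac{p(a)p'(a')}{p'(a)p(a')},$$
where the maximum is over the support. It is infinite when the supports differ. It satisfies the triangle inequality, it does not increase under conditioning on an event or taking marginals, and $p'=e^{\pm\varrho(p,p')}p$.

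Let $p,q$ be strictly positive probability vectors on finite sets $\mathsf A,\mathsf B$. We say that $R\subset\mathsf A\times\mathsf B$ has *margin* $\kappa\ge0$ if
$$e^{\kappa}\,p(U)\,q(D)\le p(U^c)\,q(D^c)\qquad\text{whenever }(U\times D)\cap R=\varnothing.\tag{3.1}$$
For $\kappa=0$ this says that $p(U)+q(D)\le1$. By the marriage theorem in Strassen's form [22], that is equivalent to the existence of a coupling of $p$ and $q$ supported on $R$.

**Lemma 3.2.**

1. *If $R$ has margin $\kappa$ and $\varrho(p,p')+\varrho(q,q')\le\kappa$, then some coupling of $p'$ and $q'$ is supported on $R$.*
2. *If, for every $p'$ with $\varrho(p,p')\le\kappa$, some coupling of $p'$ and $q$ is supported on $R$, then $R$ has margin $\kappa$.*

*Proof.* Suppose that $U\times D$ is nonempty and disjoint from $R$. In the first claim, (3.1) shows that $U^c$ and $D^c$ are nonempty. Passing from $p$ to $p'$ multiplies the odds $p(U)/p(U^c)$ by at most $e^{\varrho(p,p')}$, and likewise for $q$. Hence $p',q'$ satisfy (3.1) with margin $0$.

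For the second claim, take $p'$ proportional to $(e^\kappa1_U+1_{U^c})\,p$. The inequality $p'(U)+q(D)\le1$ is then exactly (3.1). ∎

Call $a\in\mathsf A$ *pinned* by a relation if it is related to exactly one point of $\mathsf B$. The next lemma pins most points of small mass. The factor by which it reduces the margin does not depend on the sizes of $\mathsf A$ and $\mathsf B$.

**Lemma 3.3.** *Let $R$ have margin $\kappa\in(0,1]$, and let $0<\delta<1$. Suppose that $q(b)\ge\tau>0$ for all $b$, and that $\theta>0$ satisfies*
$$\delta^2\kappa\,\tau\ge32\,\theta\log(8/\tau).$$
*Put $\mathsf A_0=\{a:p(a)\le\theta\}$. Then there is a relation $R'\subset R$ with margin $\delta\kappa/8$ whose pinned points have total mass at least $p(\mathsf A_0)-2\delta$.*

*Proof.* For $D\subset\mathsf B$, let $\mathcal N(D)$ be the set of points related to some point of $D$, and let
$$\sigma(D)=p(\mathcal N(D))-q(D)\ge0.$$
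Applying (3.1) with $U=\mathcal N(D)^c$, and using $p(U^c)\ge q(D)$, we obtain
$$\sigma(D)=p(U^c)q(D^c)-p(U)q(D)\ge(1-e^{-\kappa})\,p(U^c)q(D^c)\ge\tfrac\kappa2\,q(D)q(D^c).\tag{3.2}$$

Fix a coupling $p(a)K(a,b)$ of $p$ and $q$ supported on $R$. Independently for each $a\in\mathsf A_0$, do the following. With probability $\delta$, leave $a$ untouched. Otherwise draw $b$ from $K(a,\cdot)$, and delete all pairs $(a,b')$ with $b'\ne b$. Call the resulting relation $R'$, and define $\sigma'$ from it as above.

The loss $\Lambda=\sigma(D)-\sigma'(D)$ is the mass of those points of $\mathcal N(D)$ that drew a point outside $D$. It is a sum of independent variables with values in $[0,\theta]$, and
$$\mathbf E\Lambda\le(1-\delta)\sum_{a\in\mathcal N(D)}p(a)K(a,D^c)=(1-\delta)\,\sigma(D).$$
Let $j=\min(|D|,|D^c|)\ge1$. By (3.2), $\sigma(D)\ge\kappa\tau j/4$. Bernstein's inequality therefore gives
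$$\mathbf P\big(\sigma'(D)<\tfrac\delta2\sigma(D)\big)\le\exp\Big(-\frac{\delta^2\sigma(D)}{8\theta}\Big)\le(\tau/8)^j.$$
As $|\mathsf B|\le1/\tau$, at most $2\tau^{-j}$ sets $D$ have a given value of $j$. The sum of these probabilities over all $D$ is thus at most $2/7$. By Markov's inequality, the untouched points of $\mathsf A_0$ have mass greater than $2\delta$ with probability at most $1/2$.

Fix an outcome for which none of these events occurs. Since $\sigma'(\varnothing)=\sigma'(\mathsf B)=0$, we have $\sigma'(D)\ge\frac{\delta\kappa}4q(D)q(D^c)$ for every $D$. If $U\times D$ is disjoint from $R'$, then $1-p(U)-q(D)\ge\sigma'(D)\ge0$. In particular $q(D^c)\ge p(U)$, and so
$$p(U^c)q(D^c)-p(U)q(D)=1-p(U)-q(D)\ge\tfrac{\delta\kappa}4\,p(U)q(D).$$
It remains to note that $1+\delta\kappa/4\ge e^{\delta\kappa/8}$. ∎

### 3.2. Cells

A *$g$-cell* is a maximal interval of $\mathbb Z$ that meets no occurrence of $u^g$ in $V$. Cells are a.s. finite by ergodicity. If $g'>g$, every $g$-cell is contained in a $g'$-cell.

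An occurrence of $u^g$ that covers a given site contains an occurrence of $u^{\lfloor g/2\rfloor}$ that starts or ends within distance $L$ of that site. By part 1 of Condition (M), it follows that a.s. the origin lies in a $g$-cell for all large $g$, and that these cells increase to $\mathbb Z$.

The word $s=V_I$ carried by a $g$-cell $I$ is called its *skeleton*. We consider only skeletons that occur with positive probability, and regard $g$ as part of the data of $s$. Let $\bar I$ be $I$ extended by $gL$ sites on each side. The event
$$C(s,I)=\{I\text{ is a $g$-cell with skeleton }s\}$$
is exactly the event $\{V_{\bar I}=u^gs\,u^g\}$. On this event, no other $g$-cell meets $\bar I$. Let $p_s$ and $q_s$ be the laws of $Y_I$ and $Z_I$ given $C(s,I)$. By stationarity, they do not depend on the position of $I$.

**Lemma 3.4.** *Let $O\in\sigma(V_t,Y_t:t\notin\bar I)$ satisfy $\mathbf P(C(s,I)\cap O)>0$. Then the law of $Y_I$ given $C(s,I)\cap O$ is within Hilbert distance $4\psi_g$ of $p_s$. The same holds for $Z$ and $q_s$.*

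*Proof.* Let $G$ and $G'$ be the events that $u^g$ occurs immediately to the left and to the right of $I$, and put $C_y=C(s,I)\cap\{Y_I=y\}$. If $A$ and $A'$ are cylinders to the left and right of $\bar I$, two applications of Condition (M) give
$$\mathbf P(A\cap C_y\cap A')=e^{\pm2\psi_g}\,\mathbf P(A\mid G)\,\mathbf P(C_y)\,\mathbf P(A'\mid G').$$
Thus $\mathbf P(O\cap C_y)\,p_s(y')\le e^{4\psi_g}\,\mathbf P(O\cap C_{y'})\,p_s(y)$ for all $y,y'$ when $O=A\cap A'$. Both sides are measures in $O$, so the inequality holds for every $O$. ∎

In particular, on $C(s,I)$ the law of $Y_I$ given all of $V$ is a.s. within distance $4\psi_g$ of $p_s$.

The following form of the Shannon–McMillan theorem is proved in the Appendix. For $J\subset I$ we write $p_s(y_J)$ for the marginal probability of the subword $y_J$.

**Lemma 3.5.** *Let $I$ be the $g$-cell containing the origin, let $s$ be its skeleton, and let $J\subset I$ be an interval determined by $V$. As $g\to\infty$,*
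$$\frac{\log p_s(Y_J)+h|J|}{|I|}\to0\qquad\text{and}\qquad\frac{\log q_s(Z_J)+h|J|}{|I|}\to0\qquad\text{in probability.}$$

### 3.3. The inductive step

Assume in this subsection that $h>0$.

**Definition 3.6.** Let $0<\kappa\le1$ and $0<\varepsilon<h$. A *scheme* of level $g$ with parameters $(\kappa,\varepsilon)$ assigns to each skeleton $s$ of a $g$-cell a partition $\mathcal A_s$ of $\operatorname{supp}p_s$, a partition $\mathcal B_s$ of $\operatorname{supp}q_s$, and a relation $R_s$ that is a union of products of their atoms. We require:

- **(S1)** $R_s$ has margin $\kappa$ with respect to $p_s$ and $q_s$.
- **(S2)** Every atom of $\mathcal A_s$ and of $\mathcal B_s$ has mass at least $e^{-(h-\varepsilon)|s|}$.
- **(S3)** $16\psi_g\le\min(\kappa,\varepsilon)$.

In (S1) it is immaterial whether $R_s$ is viewed as a relation between words or between atoms. Indeed, a rectangle disjoint from $R_s$ can be enlarged to one whose sides are unions of atoms.

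A scheme of level $g'>g$ *refines* one of level $g$ if related words on a $g'$-cell always have related restrictions to each $g$-cell inside it. A word $y$ on a cell with skeleton $s$ *forces* a site $t$ of that cell if all words $z$ with $(y,z)\in R_s$ have the same symbol at $t$.

**Proposition 3.7.** *Given a scheme of level $g$ and $0<\delta<1$, for all sufficiently large $g'$ there is a refining scheme of level $g'$ with the following property. With probability at least $1-4\delta$, the origin lies in a $g'$-cell $I$ and is forced by $Y_I$.*

*Proof.* The new parameters will be
$$\kappa'=\delta\kappa/16,\qquad\varepsilon'=\delta\varepsilon/5.$$
They do not depend on $g'$, so (S3) holds once $g'$ is large.

Fix the skeleton $s$ of a $g'$-cell $I$, and let $n=|I|$. The skeleton determines the $g$-cells $I_1,\dots,I_r$ inside $I$, listed from left to right, and their skeletons $s_1,\dots,s_r$.

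*Step 1: the product relation.* Let $R^0_s$ consist of the pairs in $\operatorname{supp}p_s\times\operatorname{supp}q_s$ whose restrictions to each $I_j$ lie in $R_{s_j}$. Let $\mathcal A^0_s$ and $\mathcal B^0_s$ classify words by the atoms containing their restrictions to $I_1,\dots,I_r$.

By Lemma 3.4, the law under $p_s$ of $y_{I_j}$ given $y_{I_1},\dots,y_{I_{j-1}}$ is within distance $4\psi_g$ of $p_{s_j}$, and likewise for $q_s$. By (S2) and (S3), every atom of $\mathcal A^0_s$ and $\mathcal B^0_s$ therefore has mass at least
$$\prod_{j=1}^re^{-4\psi_g-(h-\varepsilon)|s_j|}\ge e^{-(h-\varepsilon/2)n}.\tag{3.3}$$

We claim that $R^0_s$ has margin $\kappa/2$. Let $\varrho(p',p_s)\le\kappa/2$, and couple $p'$ with $q_s$ one cell at a time. Given the words already chosen on $I_1,\dots,I_{j-1}$, the two conditional laws on $I_j$ are within distance $\kappa/2+4\psi_g$ of $p_{s_j}$ and within distance $4\psi_g$ of $q_{s_j}$, respectively. These distances sum to at most $\kappa$, so by Lemma 3.2 the two laws have a coupling supported on $R_{s_j}$. After the last cell, draw the remaining symbols of each word from their own conditional law. This gives a coupling of $p'$ and $q_s$ supported on $R^0_s$, and the claim follows from the second part of Lemma 3.2.

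*Step 2: finer partitions.* A finite ordered set of total mass at least $\eta$ can be cut into intervals, each of mass at least $\eta$ and less than $2\eta$ plus the mass of its heaviest point. To do so, close each interval as soon as its mass reaches $\eta$, and join any remainder to the last interval. The intervals of mass greater than $3\eta$ then have total mass at most three times that of the points of mass greater than $\eta$.

Set
$$\theta=e^{-(h-\varepsilon')n},\qquad\tau=e^{-(h-2\varepsilon')n}.$$
By (3.3), all atoms of $\mathcal A^0_s$ and $\mathcal B^0_s$ have mass at least $\tau\ge\theta$. Order the words in each atom lexicographically. Cut the atoms of $\mathcal A^0_s$ with $\eta=\theta$ to obtain $\mathcal A_s$, and those of $\mathcal B^0_s$ with $\eta=\tau$ to obtain $\mathcal B_s$. Then (S2) holds with $\varepsilon'$.

*Step 3: pinning.* We have $\tau/\theta=e^{\varepsilon'n}$ and $\log(8/\tau)\le hn+3$. Hence there is an $n_0$, independent of $g'$, such that for $n\ge n_0$ Lemma 3.3 applies to $R^0_s$, viewed as a relation between $\mathcal A_s$ and $\mathcal B_s$, with $\kappa/2$ and $3\theta$ in place of $\kappa$ and $\theta$. Let $R_s$ be the relation it provides. For $n<n_0$ put $R_s=R^0_s$. In either case $R_s$ has margin $\kappa'$, so we have constructed a refining scheme.

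*Step 4: forcing.* Let $J$ consist of the first $\lceil(1-\delta)n\rceil$ sites of $I$. Call an atom of $\mathcal B_s$ *clean* if all its words agree on $J$. Let $\alpha(s)$ be the total mass of the atoms of $\mathcal A_s$ that are heavier than $3\theta$, and let $\beta(s)$ be the total mass of the atoms of $\mathcal B_s$ that are not clean.

If $n\ge n_0$, the pinned atoms have mass at least $1-\alpha(s)-2\delta$. Since $R_s$ supports a coupling, those whose partner is not clean have mass at most $\beta(s)$. Therefore
$$p_s\{y:y\text{ forces every site of }J\}\ge1-2\delta-\alpha(s)-\beta(s).\tag{3.4}$$

From now on let $I$ be the $g'$-cell containing the origin, and let $g'\to\infty$, so that $n\to\infty$ a.s. Given $I$ and $s$, the words $Y_I$ and $Z_I$ have laws $p_s$ and $q_s$. Given $s$, the position of the origin in $I$ is uniform by stationarity, so $\mathbf P(0\in I\setminus J)\le\delta$. In view of (3.4), it suffices to show that $\alpha(s)$ and $\beta(s)$ tend to zero in probability.

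By Step 2, $\alpha(s)\le3\,p_s\{y:p_s(y)>\theta\}$. This tends to zero by Lemma 3.5.

To estimate $\beta(s)$, classify the words $z$ by their atom of $\mathcal B^0_s$ together with their prefix $z_J$. Each class is a lexicographic interval within its atom. Let $\mathcal T$ be the family of classes whose prefix satisfies
$$q_s(z_J)\ge e^{-h|J|-\varepsilon'n}.$$
By Lemma 3.5, the union of $\mathcal T$ has mass tending to one in probability.

Let $n_*$ be the length of the longest $g$-cell in $I$. As $u^g$ occurs with positive frequency, the ergodic theorem gives $n_*/n\to0$ a.s. The prefix $z_J$ determines the atoms on all $g$-cells contained in $J$. The remaining $g$-cells have total length at most $n-|J|+n_*$, and $|\mathcal B_{s_j}|\le e^{(h-\varepsilon)|s_j|}$ by (S2). Consequently
$$\log|\mathcal T|\le h|J|+\varepsilon'n+(h-\varepsilon)(n-|J|+n_*)\le(h-4\varepsilon')n+o(n).$$

An atom of $\mathcal B_s$ that is not clean is an interval contained in no single class. Each class meets at most two such atoms. Considering separately the atoms heavier than $3\tau$, the other atoms that meet a class in $\mathcal T$, and the rest, we find
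$$\beta(s)\le3\,q_s\{z:q_s(z)>\tau\}+6\tau|\mathcal T|+\Big(1-q_s\big(\textstyle\bigcup\mathcal T\big)\Big).$$
The first and last terms tend to zero in probability by Lemma 3.5. The middle term is at most $e^{-2\varepsilon'n+o(n)}$. ∎

### 3.4. Proof of Theorem 3.1

Suppose first that $h=0$. Then every $p_s$ is a point mass. Otherwise, by Lemma 3.4, the word $Y_I$ on each cell with skeleton $s$ would have entropy bounded away from zero, given $V$ and the words on earlier cells. Such cells occur with positive frequency, which would give $h>0$. Hence $Y$ is a finitary function of $V$. The same holds for $Z$, and the theorem follows.

Now let $h>0$. For large $g_0$, the trivial partitions and the full relations form a scheme with parameters $(1,h/2)$. Apply Proposition 3.7 repeatedly with $\delta_k\to0$, exchanging the roles of $Y$ and $Z$ at each step. We obtain successively refining schemes of levels $g_0<g_1<\cdots$. By stationarity, almost surely every site is forced by $Y$ at some level. Likewise, almost surely every site is forced by $Z$ at some level.

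Define $\varphi(v,y)_t$ to be the symbol forced at $t$ by $y$, at the first level where there is one. This map commutes with the shift. It is finitary: if that level is attained on the cell $I$, then the level and the symbol are both determined by $v_{\bar I}$ and $y_I$. Define $\varphi'(v,z)$ symmetrically.

Let $\mathbf P_v$ and $\mathbf Q_v$ be the laws of $Y$ and $Z$ given $V=v$, and fix a typical $v$. For large $k$ let $I_k$ be the $g_k$-cell containing the origin. By Lemma 3.4, (S3) and Lemma 3.2, there is a coupling of $\mathbf P_v$ and $\mathbf Q_v$ under which the two words on $I_k$ are related. The words on all cells of lower level inside $I_k$ are then related as well.

Since $I_k\uparrow\mathbb Z$, a weak limit point of these couplings is a coupling of $\mathbf P_v$ and $\mathbf Q_v$ under which the words on every cell of every level are related. Under this coupling,
$$z=\varphi(v,y)\qquad\text{and}\qquad y=\varphi'(v,z)\qquad\text{almost surely.}$$
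Thus, for almost every $v$, the map $\varphi(v,\cdot)$ sends $\mathbf P_v$ to $\mathbf Q_v$ and has inverse $\varphi'(v,\cdot)$. The required isomorphism is $(v,y)\mapsto(v,\varphi(v,y))$. ∎

## 4. Proof of Theorem 2.2

We apply Theorem 3.1 twice. The first application separates $Y$ into a sparse factor $N$ and an independent i.i.d. process $W$. The second takes its markers from $W$ and replaces $N$ by an i.i.d. process.

### 4.1. Forgetting

The following version of Birkhoff's contraction argument is proved in the Appendix.

**Lemma 4.1.** *Let $\mathcal C$ be a convex cone of nonnegative functions, and let $S$ be a linear operator that preserves it. Suppose that there are a linear functional $\ell$, nonnegative on $\mathcal C$, an element $f_0\in\mathcal C$ with $\ell(f_0)>0$, and a constant $0<c<1$ such that*
$$c\,\ell(f)f_0\preceq Sf\preceq c^{-1}\ell(f)f_0\qquad\text{for all }f\in\mathcal C.$$
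*Put $\epsilon_j=c^{-4}(1-c^2)^{j-1}$. For all $j\ge1$ and $f,f'\in\mathcal C$ with $\ell(f')>0$, there is a number $a\ge0$ such that*
$$a\,S^jf'\preceq S^jf\preceq(1+\epsilon_j)\,a\,S^jf'.$$

We use the lemma as follows. Suppose that $\mathbf P(\Gamma)>0$, and that there are $f,f'\in\mathcal C$ such that
$$\mathbf P(A\cap\Gamma\cap A')=\mathbf E[1_A\,S^jf(X_0)],\qquad\mathbf P(A\cap\Gamma)=\mathbf E[1_A\,S^jf'(X_0)]\tag{4.1}$$
for all $A$ in some $\sigma$-field. Then $\ell(f')>0$. Comparing a general $A$ with the sure event gives
$$\mathbf P(A\cap A'\mid\Gamma)=e^{\pm\epsilon_j}\,\mathbf P(A\mid\Gamma)\,\mathbf P(A'\mid\Gamma).\tag{4.2}$$

Assume now Condition (D). Taking $S=P^m$ and $\Gamma$ the sure event, and using (2.1), we find that $Y$ is $\psi$-mixing.

The theorem is trivial if $Y$ is deterministic, so we exclude this case. By $\psi$-mixing there are then $r\ge1$ and $\rho<1$ such that
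$$\mathbf P(Y_t=y\mid Y_k,\ k\le t-r)\le\rho\qquad\text{for all }y\in F.\tag{4.3}$$
In particular, each word of length $n$ has probability at most $\rho^{\lfloor n/r\rfloor}$, and $h(Y)>0$.

### 4.2. Construction of the markers

**Lemma 4.2.** *There is a sliding block factor $N$ of $Y$ such that $h(N)<h(Y)$ and $(N,Y)$ satisfies Condition (M).*

*Proof.* If a word of length $n$ has a given period $k\le3n/4$, then its last quarter is determined by the preceding symbols. By (4.3), the probability that $Y_1\cdots Y_n$ has any such period is at most $n\rho^{\lfloor n/(4r)\rfloor}$. For large $n\ge2m$ we may therefore choose a word $v$ of length $n$ and of positive probability that has no period at most $3n/4$. Define
$$N_t=1\{Y_t\cdots Y_{t+n-1}=v\}.$$
Since $\mathbf P(N_0=1)\le\rho^{\lfloor n/r\rfloor}$, we have $h(N)<h(Y)$ when $n$ is large.

Put $L=n+m$ and $u=10^{L-1}$. If $v$ occurs at two sites that are $L$ apart, then it cannot occur at a site between them. Such an occurrence would be within distance $L/2\le3n/4$ of one of the two, and would give $v$ a short period. The zeros in $u$ thus place no constraint on the $m$ symbols between the two copies of $v$.

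It follows that $\Gamma_g$ contains the event that $v$ occurs at $1,L+1,\dots,gL+1$. By Condition (D), this event has positive probability. By (4.3), $\mathbf P(\Gamma_g)\to0$.

Let $A$ and $A'$ be cylinders as in part 2 of Condition (M). On $\Gamma_g$ we have $Y_1\cdots Y_n=v$, so $A$ may be replaced by an event determined by $(Y_t)_{t\le0}$. Moreover,
$$\Gamma_g\cap A'=\{v\text{ occurs at }jL+1\text{ for }0\le j\le g-2\}\cap A'',$$
where $A''=\{N_{(g-1)L+1}\cdots N_{gL}=u\}\cap A'$ depends on finitely many $Y_t$ with $t>(g-1)L$. The same description applies to $\Gamma_g$ itself.

By (2.1), the identities (4.1) therefore hold with $S=M(v)P^m$ and $j=g-1$, where $f$ and $f'$ are finite sums of functions of the form $M(w)1$. The operator $S$ satisfies the hypothesis of Lemma 4.1 with $\ell=\lambda$ and $f_0=M(v)1$. Now (4.2) completes the proof. ∎

### 4.3. Removal of the markers

**Proposition 4.3.** *Let $N$ be any $\psi$-mixing process, and let $W$ be an independent i.i.d. process of positive entropy. Then $(W,N)$ is finitarily Bernoulli.*

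*Proof.* Let $u$ be a letter with $0<\mathbf P(W_0=u)<1$. Let $W'$ be an i.i.d. process, independent of $W$, with $h(W')=h(N)$. The processes $(W,N)$ and $(W,W')$ are mixing. By independence, both satisfy Condition (M) with the word $u$. By Theorem 3.1 they are finitarily isomorphic, and $(W,W')$ is i.i.d. ∎

To finish the proof of Theorem 2.2, take $N$ from Lemma 4.2. Let $W$ be an i.i.d. process, independent of $N$, with entropy $h(Y)-h(N)>0$. The process $(N,W)$ is ergodic. It inherits Condition (M) from $(N,Y)$, as one sees by restricting that condition to events determined by $N$ and using the independence of $W$.

By Theorem 3.1, $(N,Y)$ is finitarily isomorphic to $(N,W)$. The former is finitarily isomorphic to $Y$, because $N$ is a sliding block factor of $Y$. For the same reason $N$ is $\psi$-mixing, so the latter is finitarily Bernoulli by Proposition 4.3. ∎

## 5. Proofs of Theorems 2.1 and 2.4

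### 5.1. Proof of Theorem 2.1

The implication $2\Rightarrow1$ holds because i.i.d. processes are totally ergodic. If $P$ is aperiodic, then some $P^m$ has strictly positive entries. Condition (D) then holds for the cone of all nonnegative functions, and Theorem 2.2 applies.

Suppose next that $P$ has period $d$ and that $Y$ is totally ergodic. Let $E_r$, $r\in\mathbb Z/d\mathbb Z$, be the cyclic classes, and put
$$\mathbf P_r=\mathbf P(\,\cdot\mid X_0\in E_r),\qquad\lambda_r=\lambda(\,\cdot\mid E_r).$$
The law of $Y$ under $\mathbf P_r$ is $\Theta^d$-invariant, and it is absolutely continuous with respect to the law of $Y$ under $\mathbf P$. The latter is $\Theta^d$-ergodic, so the two laws coincide.

Denote the canonical representation of $Y$ by $\tilde M,\tilde P,\tilde\lambda$. For $f:E\to\mathbb R$, define a function of the observed past by
$$\Phi_rf=\mathbf E_r[f(X_0)\mid Y_k,\ k\le0].$$
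It depends only on the restriction of $f$ to $E_r$. The shift sends $\mathbf P_r$ to $\mathbf P_{r+1}$, and all these measures give $Y$ the same law. The tower property therefore yields
$$\Phi_r1=1,\qquad\tilde\lambda(\Phi_rf)=\lambda_r(f),\qquad\tilde M(y)\,\Phi_{r+1}f=\Phi_r(M(y)f).$$
Thus the convex cone generated by the functions $\Phi_rf$ with $f\ge0$ contains $1$ and is preserved by each $\tilde M(y)$.

Choose a multiple $m$ of $d$ such that $P^m$ is strictly positive on every $E_r\times E_r$. There is a constant $0<c<1$ such that $c\lambda_r(f)\le P^mf\le c^{-1}\lambda_r(f)$ on $E_r$, for all $r$ and all $f\ge0$. Since $\tilde P^m\Phi_rf=\Phi_r(P^mf)$, applying $\Phi_r$ proves part 2 of Condition (D) for the generators of the cone, and hence for the cone. Theorem 2.2 gives $1\Rightarrow2$.

The last assertion follows from [12] and the invariance of entropy under isomorphism. ∎

### 5.2. Sufficiency of Condition (K)

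We prove $1\Rightarrow2$ in Theorem 2.4; the implication $2\Rightarrow3$ is trivial. If $Y$ is deterministic, the assertion is Theorem 2.1 applied to $X$. Assume that it is not, so that (4.3) holds.

Let $M(w)$ have nonempty support $D\times D'$. By irreducibility there is a word $w'$ with $M(w')_{ji}>0$ for some $j\in D'$ and $i\in D$. Put $u=ww'$. The nonzero rows of $M(w)$ all have the same support, so $M(u)$ has support of the form $D\times D''$, with $i\in D\cap D''$.

Define $\Gamma_g$ using this word $u$ and $V=Y$. Then $\mathbf P(\Gamma_g)>0$ because $M(u)_{ii}>0$, and $\mathbf P(\Gamma_g)\to0$ by (4.3). On the cone of nonnegative vectors, $S=M(u)$ satisfies the hypothesis of Lemma 4.1 with
$$\ell(f)=\sum_{k\in D''}f(k),\qquad f_0=1_D.$$
For events $A$ and $A'$ in the past and future of $(Y,X)$, the Markov property gives (4.1) with $j=g$, $f'=1$ and $f(k)=\mathbf P(A'\mid X_{g|u|}=k)$. Hence $(Y,X)$ satisfies Condition (M).

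So does $(Y,W)$, where $W$ is i.i.d., independent of $Y$, and has entropy $h(Y,X)-h(Y)$. Theorem 3.1 provides the isomorphism. ∎

### 5.3. Necessity of Condition (K)

Assume assertion 3 of Theorem 2.4. Then there are a state $i$ and words $a,b$ of positive probability such that $X_0=i$ a.s. whenever $Y$ reads $a$ and $W$ reads $b$ on some window $[-n,n]$. Write $a=a^-a^+$, where $a^-$ occupies $[-n,0]$. There are states $j_0,k_0$ with $M(a^-)_{j_0i}>0$ and $M(a^+)_{ik_0}>0$.

If a word $axa$ has positive probability, then by independence there is positive probability that $Y$ reads $axa$ while $W$ reads $b$ under both copies of $a$. Therefore, for every word $x$,
$$M(axa)\ne0\quad\Longrightarrow\quad M(a^+xa^-)_{ii}>0.\tag{5.1}$$

For a word $w$ that ends with $a^-$, call a state $j$ *bad* if row $j$ of $M(wa^+)$ is nonzero but $M(w)_{ji}=0$. We claim that some such $w$ has $M(wa^+)\ne0$ and no bad states.

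Start with $w=a^-$. If $j$ is bad, use irreducibility to choose $x$ with $M(wa^+x)_{jj_0}>0$, and put $w'=wa^+xa^-$. Then $M(w')_{ji}>0$ and $M(w'a^+)_{jk_0}>0$, so $j$ is not bad for $w'$. Moreover, $w'a^+$ ends with $axa$, so (5.1) applies. It shows that $M(w)_{ki}>0$ implies $M(w')_{ki}>0$ for every state $k$. Zero rows of $M(wa^+)$ remain zero in $M(w'a^+)$. Thus $w'$ has strictly fewer bad states than $w$, and the claim follows by iteration.

The same argument, with columns in place of rows and extensions to the left, gives a word $\tilde w$ that begins with $a^+$ and has the following properties: $M(a^-\tilde w)\ne0$, and $M(\tilde w)_{ik}>0$ whenever column $k$ of $M(a^-\tilde w)$ is nonzero.

The word $w\tilde w$ begins with $wa^+$ and ends with $a^-\tilde w$. Hence
$$M(w\tilde w)_{jk}>0\quad\Longleftrightarrow\quad M(w)_{ji}>0\ \text{ and }\ M(\tilde w)_{ik}>0.$$
The right side describes a nonempty product set, so Condition (K) holds. ∎

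## 6. Sufficient conditions and a counterexample

### 6.1. Proof of Corollary 2.3

In the first case, Condition (D) holds for the cone of all bounded nonnegative functions.

In the second case we use the log-Hölder cones familiar from [16]. After recoding, the shift of finite type has memory one and the factor is given by a map $\xi$ on symbols. Let $E$ be the space of admissible pasts. By the Ruelle–Perron–Frobenius theorem [5, Chapter 1], the conditional probability of the next symbol $a$ given the past $x$ has a version $\gamma(x,a)$ with the following properties. It is bounded below by some $\gamma_0>0$ on admissible transitions, and there are $K_0<\infty$ and $0<\vartheta<1$ such that
$$\gamma(x,a)\le e^{K_0\vartheta^n}\gamma(x',a)$$
whenever $x$ and $x'$ share their last $n\ge1$ symbols. The model is given by
$$M(y)f(x)=\sum_{a:\,\xi(a)=y}\gamma(x,a)f(xa).$$

Let $\mathcal C_K$ be the cone of bounded $f\ge0$ with $f(x)\le e^{K\vartheta^n}f(x')$ for all such $x,x'$ and $n$. Choose $K$ so large that $K'=K_0+\vartheta K<K$. Then $M(y)\mathcal C_K\subset\mathcal C_{K'}\subset\mathcal C_K$.

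Choose $m$ such that any symbol can follow any other in exactly $m$ steps. Let $f\in\mathcal C_K$ with $\sup f=1$, and put $\tilde f=P^mf\in\mathcal C_{K'}$. There is a symbol such that $f\ge e^{-K}$ on all pasts ending with it. Therefore $c_0\le\tilde f\le1$, where $c_0=e^{-K}\gamma_0^m$, and consequently $c_0\le\lambda(f)\le1$.

Fix $x,x'$ and $n$ as above, and write $k=e^{K\vartheta^n}$ and $k'=e^{K'\vartheta^n}$. By convexity, $k'-1\le(K'/K)(k-1)$. For $0\le t\le(1-K'/K)c_0$ we have
$$k(\tilde f(x')-t)-(\tilde f(x)-t)\ge(k-k')c_0-(k-1)t\ge0,$$
so that $\tilde f-t\in\mathcal C_K$. For $t\ge2$ we have
$$k(t-\tilde f(x'))-(t-\tilde f(x))\ge(k-1)-(k'-1)\ge0,$$
so that $t-\tilde f\in\mathcal C_K$. Hence Condition (D) holds with $c=c_0\min(1-K'/K,\,1/2)$.

Finally, a Markov partition represents a mixing Anosov diffeomorphism with a Hölder equilibrium state as a continuous image of a Gibbs measure of the above kind, in such a way that almost every point has a unique preimage [5, Chapters 3 and 4]. By compactness, the inverse is continuous on the set of these points. The last assertion of the corollary follows. ∎

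**Remark 6.1.** If $Y$ is $m$-dependent, then in its canonical representation $P^mf=\lambda(f)1$ on the cone generated by the functions $M(w)1$. Theorem 2.2 thus contains Smorodinsky's theorem [21] as well.

### 6.2. A countable state space

In view of Rudolph's theorem [20], one might expect exponential return times of the signal to suffice when $E$ is countable. This is false, even under a one-sided Doeblin condition.

**Proposition 6.2.** *There is an irreducible chain on a countable state space with $P(x,\cdot)\ge\lambda/3$ for all $x$, and a binary function of it that is not finitarily Bernoulli.*

*Proof.* Let $E$ be the set of binary words of length at least $3$, and let $\lambda(w)=2^{2-2|w|}$. At each step, with probability $2/3$ the first letter of the current word is moved to the end. Otherwise a new word is drawn from $\lambda$. Let $Y_t$ be the first letter of $X_t$.

Condition on the times of the draws and on the lengths of the words drawn. If a draw took place at time $0$, $-1$ or $-2$, then $Y_0$ is a fair bit independent of its past. Hence
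$$h(Y)\ge\tfrac{19}{27}\log2>\log\tfrac32 .$$

Suppose that an i.i.d. process $Z$, with marginal $q$ and entropy $h(Y)$, is a finitary factor of $Y$. Let $G_n$ be the event that $Y_{-n}\cdots Y_n$ determines $Z_0$. For large $n$,
$$\mathbf E\big[-1_{G_n}\log q(Z_0)\big]>\log\tfrac32 .$$
By the ergodic theorem, some word $w$ of length $l\ge3$ determines symbols $z_t$ at a set of sites $J\subset[1,l]$ such that
$$\eta:=\prod_{t\in J}q(z_t)<(2/3)^l .$$
For every $k\ge1$ we then have
$$\lambda(w)\,(2/3)^{kl}\le\mathbf P(Y_1\cdots Y_{kl}=w^k)\le\eta^k,$$
which is impossible for large $k$. ∎

**Remark 6.3.** We obtain no bounds on the coding lengths. Finite expected lengths cannot be achieved in general, even for Markov chains [18]. Proposition 4.3 shows that every $\psi$-mixing process becomes finitarily Bernoulli after an independent i.i.d. process of arbitrarily small positive entropy is adjoined. We have not been able to decide whether this additional process can always be dispensed with.

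## Appendix: Supplementary proofs

### A.1. Proof of Lemma 3.5

It suffices to treat $Y$. Put $n=|I|$. For $1\le r\le\infty$, let $\iota_r$ be minus the logarithm of the conditional probability of the realized symbol $Y_0$, given $V$ and the preceding $r$ symbols of $Y$. By Pinsker's formula, $\mathbf E\iota_r\downarrow\mathbf E\iota_\infty=h$. Since $J\subset[-n,n]$ is an interval and $n\to\infty$, the ergodic theorem gives
$$\sum_{t\in J}\iota_r\circ\Theta^t=|J|\,\mathbf E\iota_r+o(n)\qquad\text{a.s.}$$

Let $\mathcal G\supset\sigma(V)$ be a $\sigma$-field, and let $\nu$ be a $\mathcal G$-measurable probability vector on the words indexed by $J$. Writing $\mathbf P(Y_J\mid\mathcal G)$ for the conditional probability of the realized word, we have $\mathbf E[\nu(Y_J)/\mathbf P(Y_J\mid\mathcal G)]\le1$. By Markov's inequality,
$$\log\nu(Y_J)\le\log\mathbf P(Y_J\mid\mathcal G)+o(n)\qquad\text{in probability.}$$

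First let $\nu$ be the marginal of $p_s$, and let $\mathcal G$ be generated by $V$ and the symbols of $Y$ to the left of $J$. This gives $\log p_s(Y_J)\le-h|J|+o(n)$.

Next let $\mathcal G=\sigma(V)$. Let $\nu$ draw the first $r$ symbols uniformly, and each later symbol from its conditional law given $V$ and the preceding $r$ symbols. This gives $\log\mathbf P(Y_J\mid V)\ge-|J|\,\mathbf E\iota_r-o(n)$. By Lemma 3.4, $p_s(Y_J)\ge e^{-4\psi_g}\mathbf P(Y_J\mid V)$. Letting $r\to\infty$ yields the reverse bound. ∎

### A.2. Proof of Lemma 4.1

Note first that $\ell(f')>0$ implies $\ell(Sf')\ge c\,\ell(f')\ell(f_0)>0$. With $r=\ell(f)/\ell(f')$, the hypothesis gives
$$c^2r\,Sf'\preceq Sf\preceq c^{-2}r\,Sf'.$$

Suppose now that $\phi,\phi'\in\mathcal C$ satisfy $a\phi'\preceq\phi\preceq b\phi'$ and $\ell(\phi')>0$. Put $t=\ell(\phi)/\ell(\phi')\in[a,b]$. Then
$$S(\phi-a\phi')\succeq c(t-a)\,\ell(\phi')f_0\succeq c^2(t-a)\,S\phi',$$
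and similarly $S(b\phi'-\phi)\succeq c^2(b-t)\,S\phi'$. Thus $S\phi$ and $S\phi'$ satisfy the same inequalities with $[a,b]$ replaced by a subinterval of length $(1-c^2)(b-a)$. Apply this $j-1$ times, starting from $[c^2r,\,c^{-2}r]$. ∎
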